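\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\crit}{\mathrm{crit}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\title[Maass-Jacobi Poincar\'e series and Heegner cycles]
{Maass-Jacobi Poincar\'e series and the non-vanishing of Heegner cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

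\begin{abstract}
The Maass-Jacobi Poincar\'e series of Mathieu moonshine have integral coefficients. For other Poincar\'e series of weight one, algebraicity is obstructed by Heegner points. In lower weights the expected obstruction is the Abel-Jacobi image of a Heegner cycle. We prove that infinitely many of these images are non-zero, for every newform with non-zero central value that is non-ordinary, or just not locally split, at one good prime $p\geq5$. Consequently, any newform with such a prime has infinitely many quadratic twists whose Bloch-Kato Selmer group has dimension one and is spanned by an algebraic cycle. Granting the period conjecture, we deduce the transcendence of the corresponding Poincar\'e series.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

In 2010, Eguchi, Ooguri, and Tachikawa \cite{EOT} recognized dimensions of representations of the Mathieu group $M_{24}$ among the coefficients of the mock modular form
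\[
H(\tau)=q^{-\frac18}\left(-2+90q+462q^2+1540q^3+\cdots\right),
\]
where $q:=e^{2\pi i\tau}$. Bringmann, Duncan, and Rolen \cite{BDR} showed that $H$ and its twinings come from Maass-Jacobi Poincar\'e series of weight one and index two. The coefficients of such a series are infinite sums of Kloosterman sums and Bessel functions, and nothing in the construction suggests that they should be integers. It is therefore natural to ask which Maass-Jacobi Poincar\'e series have algebraic coefficients, since only these can take part in moonshine.

In weight one, Bruinier and Ono \cite{BO} tied this question to the vanishing of Heegner points. Cheng and Duncan \cite{CD} used their theorem to show that the optimal mock Jacobi forms with rational coefficients span a space of dimension $34$, with a basis indexed by groups of genus zero. The arithmetic input is that a newform of weight two with non-zero central value has Heegner points of infinite order. This follows from the Gross-Zagier formula \cite{GZ} and the non-vanishing theorem of \cite{BFH}.

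In weight $2-k$, with $k\geq2$, the coefficients are periods attached to newforms of weight $2k$, by work of Alfes-Neumann, Bruinier, and Schwagenscheidt \cite{ABS}, and Heegner points give way to Heegner cycles. To describe these, let $f=\sum_{n\geq1}a_nq^n$ be a newform of weight $2k$ for $\Gamma_0(N)$, let $p$ be a prime, and fix embeddings of $\Qbar$ in $\C$ and $\C_p$. Write $\VV_f$ for the self-dual twist of the $p$-adic Galois representation of $f$. If $K$ is an imaginary quadratic field in which the primes dividing $N$ split, then the Abel-Jacobi image of the Heegner cycle is a class
\[
y_{f,K}\in H^1_{\mathrm f}(K,\VV_f)
\]
in the Bloch-Kato Selmer group (see \S\ref{sec:heeg}). Nekov\'a\v r \cite{Nek92} proved in 1992 that $y_{f,K}$ spans this group as soon as it is non-zero.

Here the argument used in weight two breaks down. Zhang's formula \cite{Zhang} shows that many Heegner cycles have non-zero height, so that they are non-zero in the Chow group (see also \cite{Du}). But the Abel-Jacobi map is not known to be injective for $k\geq2$, and so this says nothing about $y_{f,K}$. To our knowledge, it has remained open whether a general $f$ has $y_{f,K}\neq0$ for even one $K$.

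In this article we settle this problem under a mild condition at a single prime.

\begin{definition}
The prime $p$ is \emph{admissible} for $f$ if $p\nmid 6N$ and the restriction of $\VV_f\otimes\Qbar_p$ to a decomposition group at $p$ is not a direct sum of two characters.
\end{definition}

Every prime $p\nmid 6N$ at which $f$ is non-ordinary is admissible. Thus a form with complex multiplication has infinitely many admissible primes, and by Hida theory $5$ is admissible for every newform of level one or two. A conjecture of Coleman and Greenberg predicts that all $p\nmid6N$ are admissible when $f$ does not have complex multiplication (see \cite{CWE}). Write $\loc_p$ for restriction to the decomposition group determined by our embedding. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a newform of weight $2k\geq4$ for $\Gamma_0(N)$ with $L(f,k)\neq0$, let $p$ be admissible for $f$, and let $S$ be a finite set of primes containing the prime divisors of $Np$. Then there are infinitely many imaginary quadratic fields $K$, in which all primes of $S$ split, such that $\loc_p(y_{f,K})\neq0$.
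\end{theorem}

The condition on the central value can always be arranged by twisting, and we obtain the following consequence.

\begin{corollary}\label{cor:selmer}
Let $f$ be any newform of weight $2k\geq4$ for $\Gamma_0(N)$, and let $p$ be admissible for $f$. Then for infinitely many quadratic characters $\psi$, the space $H^1_{\mathrm f}(\Q,\VV_f\otimes\psi)$ has dimension one and is spanned by the class of a Heegner cycle.
\end{corollary}

We now return to Poincar\'e series. Let $P_{2-k,m}$ be the Maass-Jacobi Poincar\'e series of weight $2-k$ and index $m$ for the full Jacobi group that is attached to $(n,r)=(0,1)$ in \cite{BR,BDR}. Thus $P_{1,2}$ is, up to scale, the series that encodes $H$.

\begin{theorem}\label{thm:trans}
Assume Grothendieck's period conjecture. Let $k\geq2$, and suppose that some newform $f$ of weight $2k$ and level dividing $m$ has $L(f,k)\neq0$ and has an admissible prime. Then infinitely many coefficients of the holomorphic part of $P_{2-k,m}$ are transcendental.
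\end{theorem}

If all of these central values vanish, then $P_{2-k,m}$ is weakly holomorphic (see \cite{AS}). So, granting the period conjecture, the series of Mathieu moonshine is the only $P_{w,2}$ with $w\leq1$ that has both algebraic coefficients and a non-zero shadow.

We emphasize two limitations. We do not know how to prove that every newform has an admissible prime. Also, Theorem \ref{thm:trans} is conditional. A general period theorem has recently been announced in \cite{OAI} (see \cite[\S4]{Xiang}), but we do not use it. Theorem \ref{thm:main} and Corollary \ref{cor:selmer} depend on no conjecture.

There are several earlier non-vanishing results for Heegner cycles. Schoen \cite{Schoen} and Lilienfeldt \cite{Lil} treated individual cycles of large conductor. Burungale \cite{Bur} and Castella and Hsieh \cite{CH} treated twists by anticyclotomic characters of large conductor, with $K$ fixed. These results do not reach the trivial character, which is the one that defines $y_{f,K}$. Kriz \cite{Kriz} treated forms that are congruent to Eisenstein series. Finally, converse theorems such as that of \cite{LPV} start from the assumption that the Selmer group has rank one.

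Our method is different. By a formula of Bertolini, Darmon, and Prasanna \cite{BDP}, the logarithm of $y_{f,K}$ is the trace of a $p$-adic modular function over Heegner points. We show that sums of these traces, over varying $K$, form one side of an Eichler-Selberg formula on overconvergent modular forms. This combines the idea behind Zagier's recurrences for traces of singular moduli \cite{Zag} with Dwork's $p$-adic trace formula, as applied to modular forms by Koike \cite{Koike}. On the spectral side we isolate an Eisenstein series of critical slope. As its weight tends to one, its contribution is governed by a product $L(f,k)L(f,\chi,k)$, which can be made non-zero. The residue calculus in this step follows Coleman \cite{Col94}, and is related to the computations of $p$-adic regulators in \cite{Bes,BD}. Eisenstein series of critical slope were used by Loeffler and Rivero \cite{LR} to compare Euler systems.

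The paper is organized as follows. In \S\ref{sec:prelim} we collect facts about overconvergent forms, residues, and Heegner cycles. We prove the trace formula in \S\ref{sec:trace} and study its Eisenstein term in \S\ref{sec:eis}. In \S\ref{sec:one} we pass to weight one and prove Theorem \ref{thm:main} and Corollary \ref{cor:selmer}. Finally, we prove Theorem \ref{thm:trans} in \S\ref{sec:MJ}.

\section{Overconvergent modular forms, residues, and Heegner cycles}\label{sec:prelim}

From now on $k\geq2$ and $p\nmid6N$. We let $M\geq5$ be an even multiple of $N$ that is prime to $p$, to be chosen in \S\ref{sec:eis}. We put
\[
s:=p^{k-1},\qquad \sigma:=a_pp^{1-2k},\qquad \nu:=p^{1-2k},\qquad R(T):=1-\sigma T+\nu T^2 .
\]
Note that $s^2\nu=1/p$. By Deligne's theorem the roots of $R$ have complex absolute value $p^{k-1/2}$, so $R(s)\neq0$.

\subsection{Overconvergent modular forms}

We refer to \cite{Katz73,Col96} for the facts in this subsection. Let $X$ be the modular curve over $\C_p$ that classifies elliptic curves $E$ with an embedding $\iota\colon\mu_M\to E$, and let $\omega$ be the Hodge bundle. Let $A$ be the normalized Eisenstein series of level one and weight $p-1$. For small rational $v\geq0$ let $X(v)$ be the affinoid on which $\ord_pA\leq v$. The complement of $X(0)$ is a finite union of open discs, the supersingular discs. Write $M_w^\dagger$ for the union of the spaces $H^0(X(v),\omega^w)$ over $v>0$, and $S_w^\dagger$ for the subspace of forms that vanish at the cusps.

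The operators $U$, $V$, and $\theta$ send $\sum b_nq^n$ to $\sum b_{pn}q^n$, $\sum b_nq^{pn}$, and $\sum nb_nq^n$, respectively. The operator $U$ maps sections on $X(v/p)$ to sections on $X(v)$, so it is compact, and it acts on $M_w^\dagger/S_w^\dagger$ with finite order.

Let $w\geq3$. Then $\theta^{w-1}$ is an algebraic differential operator from $\omega^{2-w}$ to $\omega^w$. It embeds $M^\dagger_{2-w}$ in $S_w^\dagger$, and it satisfies
\[
U\theta^{w-1}=p^{w-1}\theta^{w-1}U,\qquad \theta^{w-1}V=p^{w-1}V\theta^{w-1}.
\]
It computes the de Rham cohomology of $\mathcal H_{w-2}$, the $(w-2)$th symmetric power of the Gauss-Manin connection. Coleman's description of this cohomology gives an exact sequence
\begin{equation}\label{eqn:exact}
0\to H^1_{\mathrm{par}}(X,\mathcal H_{w-2})\to S_w^\dagger/\theta^{w-1}M_{2-w}^\dagger\to\bigoplus_x\operatorname{Sym}^{w-2}H^1_{\mathrm{cris}}(E_x)(-1)\otimes\C_p,
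\end{equation}
where $x$ runs over the supersingular points, and Frobenius acts on the middle term as $p^{w-1}V$. Hence the eigenvalues of $U$ on the middle term are algebraic numbers of complex absolute value $p^{(w-1)/2}$ or $p^{w/2-1}$.

In particular, $U$ is invertible on this quotient. Since $U$ kills $\sum_{p\nmid n}a_nq^n$, this form lies in the image of $\theta^{2k-1}$. Its preimage is also killed by $U$, so it is
\[
F_0:=\sum_{p\nmid n}a_nn^{1-2k}q^n\in S^\dagger_{2-2k}.
\]

\subsection{Residues}

Let $\mathcal R_w$ be the direct limit, as $v\to0$, of the spaces of sections of $\omega^w$ on the union of annuli $0<\ord_pA<v$. It contains $M_w^\dagger$, and also the space $\mathcal D_w$ of sections on the union of the supersingular discs. The operators $U$ and $V$ act on $\mathcal R_w$, with $UV=1$ and $U(Va\cdot b)=a\cdot Ub$. We identify forms of weight two with differentials, and let $\Res\colon\mathcal R_2\to\C_p$ be the sum of the residues on the annuli. This functional vanishes on $\mathcal D_2$ and on exact differentials. It vanishes on $S_2^\dagger$ by the residue theorem. Moreover $\Res\circ\, U=\Res$, because in weight two $U$ is the trace map on differentials.

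For $b$ and $c$ of weights $w_1$ and $w_2$, define the Rankin-Cohen bracket
\[
[b,c]:=\sum_{i+j=k-1}(-1)^i\binom{w_1+k-2}{j}\binom{w_2+k-2}{i}\theta^ib\;\theta^jc .
\]
This is an algebraic bidifferential operator with values in weight $w_1+w_2+2k-2$, and its values vanish at the cusps. We only use it with $w_1+w_2=2$. For $a\in\mathcal R_{2-2k}$ we then put
\[
\langle a,b,c\rangle:=\Res\big(a\,[b,c]\big).
\]

\begin{lemma}\label{lem:rules}
The following are true.
\begin{itemize}
\item[(i)] We have $\langle a,b,c\rangle=0$ if $a,b,c$ all lie in spaces $\mathcal D_w$, or all lie in spaces $M_w^\dagger$.
\item[(ii)] We have
\begin{gather*}
\langle Va,Vb,c\rangle=s\langle a,b,Uc\rangle,\qquad
\langle Va,b,Vc\rangle=s\langle a,Ub,c\rangle,\\
\langle a,Vb,Vc\rangle=s\langle Ua,b,c\rangle .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the vanishing properties of $\Res$. The identity $[Vb,Vc]=sV[b,c]$ holds for formal $q$-series, and therefore holds as an identity of differential operators. Taking traces gives $U[Vb,c]=s[b,Uc]$ and $U[b,Vc]=s[Ub,c]$. Part (ii) now follows from $\Res\circ\,U=\Res$.
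\end{proof}

We next construct Coleman primitives on the supersingular discs.

\begin{lemma}\label{lem:prim}
Let $g$ be a classical form of weight $w\geq3$ on $X$, and let $Q\in\Qbar[T]$ have no root of complex absolute value $p^{w/2-1}$. Suppose that $g_0\in M^\dagger_{2-w}$ satisfies $\theta^{w-1}g_0=Q(p^{w-1}V)g$. Then there is $g_1\in\mathcal D_{2-w}$ with $\theta^{w-1}g_1=g$ and $Q(V)g_1=g_0$.
\end{lemma}

\begin{proof}
The Gauss-Manin connection is trivial on each residue disc. So $g=\theta^{w-1}g_2$ for some $g_2\in\mathcal D_{2-w}$, and the kernel $\mathcal K$ of $\theta^{w-1}$ on $\mathcal R_{2-w}$ lies in $\mathcal D_{2-w}$. This kernel is the space of horizontal sections of $\mathcal H_{w-2}$ on the discs, and $V$ acts on it as the crystalline Frobenius. A power of the Frobenius endomorphism of a supersingular curve is an integer, so the eigenvalues of $V$ on $\mathcal K$ are $p^{w/2-1}$ times roots of unity. Thus $Q(V)$ is invertible on $\mathcal K$. As $Q(V)g_2-g_0\in\mathcal K$, we obtain $g_1$ by adding an element of $\mathcal K$ to $g_2$.
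\end{proof}

Taking $g=f$ and $Q=R$, we obtain $F\in\mathcal D_{2-2k}$ with $\theta^{2k-1}F=f$ and $R(V)F=F_0$. Since $UF_0=0$, we have
\begin{equation}\label{eqn:UF}
UF=\sigma F-\nu VF,\qquad F_0=F-VUF .
\end{equation}
The next lemma is the only place where admissibility is used.

\begin{lemma}\label{lem:cup}
Suppose that $p$ is admissible for $f$. Let $h\in S_{2k}(\Gamma_0(M))$ have algebraic coefficients and non-zero Petersson product with $f$. Then $\Res(VF\cdot h)\neq0$.
\end{lemma}

\begin{proof}
Write $\omega_f$ and $\omega_h$ for the de Rham classes of $f$ and $h$, and $\varphi$ for Frobenius. The section $VF$ is a primitive of $p^{2k-1}Vf$, which represents $\varphi\omega_f$. By Coleman's residue formula for the cup product (\cite{Col94}, see also \cite[\S3]{BDP}), the number $\Res(VF\cdot h)$ is a non-zero multiple of $\varphi\omega_f\cup\omega_h$. We may replace $h$ by its trace to level $N$, and then by the component of that trace along $f$. This component is non-zero by hypothesis. So we must show that $\varphi\omega_f\cup\omega_f\neq0$, that is, that $\omega_f$ is not an eigenvector of $\varphi$.

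Up to a Tate twist, the $f$-part of the cohomology is the filtered $\varphi$-module of $\VV_f$ \cite{Scholl}. Its filtration jumps in degrees $0$ and $2k-1$, and $\omega_f$ spans the last step. If $\omega_f$ were an eigenvector, then weak admissibility would force its eigenvalue to have valuation $2k-1$, and the other eigenvalue to be a unit. The two eigenlines would then be weakly admissible summands, and $\VV_f$ would split at $p$.
\end{proof}

\subsection{Heegner cycles}\label{sec:heeg}

Let $D<0$ be prime to $N$, with $D\equiv r^2\pmod{4N}$. The Heegner divisor $Z_N(D,r)$ on $X_0(N)$ consists of the roots of the positive definite forms $[Na,b,c]$ of discriminant $D$ with $b\equiv r\pmod{2N}$. Its points are the pairs $(E,E[\mathfrak n])$ for which $\operatorname{End}(E)$ contains the order of discriminant $D$, where $\mathfrak n$ is the ideal of norm $N$ determined by $r$. We only need $D\equiv1\pmod 8$, so there are no extra automorphisms.

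Suppose that $D$ is the discriminant of $K$. For $x=(E,E[\mathfrak n])$ in $Z_N(D,r)$, the $(k-1)$th power of the graph of $\sqrt D$ is a cycle in $E^{2k-2}$. Applying Scholl's projector gives a null-homologous cycle $\Delta_x$ on the Kuga-Sato variety. Put $\Delta_{D,r}:=\sum_x\Delta_x$. The class $y_{f,K}$ is the $f$-component of the $p$-adic Abel-Jacobi image of $\Delta_{D,r}$ \cite{Nek92,Nek95}. A change of $r$ multiplies it by the corresponding Atkin-Lehner eigenvalue of $f$.

Now consider
\[
\Phi:=\theta^{k-1}F_0=\sum_{p\nmid n}a_nn^{-k}q^n .
\]
This is a $p$-adic modular form of weight zero, so it is a function on the ordinary locus of $X_0(N)$. If $p\nmid D$ and $p$ splits in $\Q(\sqrt D)$, then we put
\[
\Tr_{D,r}(\Phi):=\sum_{x\in Z_N(D,r)}\Phi(x).
\]
For $D$ fundamental, the formula of Bertolini, Darmon, and Prasanna states that
\begin{equation}\label{eqn:BDP}
\Tr_{D,r}(\Phi)=C\left(1-a_pp^{-k}+p^{-1}\right)\big\langle\log\loc_p(y_{f,K}),\omega_f\big\rangle ,
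\end{equation}
where $C\neq0$ and $\log$ is the Bloch-Kato logarithm. See \cite[\S3 and the proof of Theorem 5.13]{BDP}, and \cite{Cas,BDP2} for the passage from generalized to classical Heegner cycles.

\begin{lemma}\label{lem:heeg}
Suppose that the primes dividing $2Np$ split in $K$ and that $\loc_p(y_{f,K})=0$. Then $\Tr_{D,r}(\Phi)=0$ for all $(D,r)$ such that $D$ is prime to $2Np$ and $\Q(\sqrt D)=K$.
\end{lemma}

\begin{proof}
For $D$ fundamental this is (\ref{eqn:BDP}). For a prime $l\nmid 2Np$ we have \cite{GKZ}
\[
T_l\,Z_N(D,r)=Z_N(Dl^2,rl)+\left(\tfrac Dl\right)Z_N(D,r)+l\,Z_N(D/l^2,r/l),
\]
where the last term is absent unless $l^2\mid D$. As $\Phi$ is an eigenfunction of $T_l$, the claim follows by induction on the conductor.
\end{proof}

\section{A $p$-adic trace formula}\label{sec:trace}

Let $\kappa$ be an integer. For $b$ of weight $\kappa$, the map $c\mapsto F_0[b,c]$ is a differential operator from $\omega^{2-\kappa}$ to $\omega^2$. Let $B(b)$ be the value of its transpose on the constant function $1$. Then $B$ is a differential operator on $\omega^\kappa$ over some $X(v)$ with $v>0$. The differential $F_0[b,c]-B(b)c$ is exact, so
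\begin{equation}\label{eqn:Bres}
\Res\big(B(b)\,c\big)=\langle F_0,b,c\rangle .
\end{equation}
Integration by parts shows that
\begin{equation}\label{eqn:B}
B=\sum_{i=0}^{k-1}\beta_i\left(\theta^{k-1-i}F_0\right)\theta^i
\end{equation}
for certain integers $\beta_i$. In particular $B$ maps $M_\kappa^\dagger$ to $S_\kappa^\dagger$, and it commutes with the diamond operators. Write $U_M$ for the usual Atkin operator at level $M$.

\begin{theorem}\label{thm:trace}
Let $a\in(\Z/M\Z)^\times$ and $n\geq1$. The trace of $\langle a\rangle U_MU^nB$ on $S_\kappa^\dagger$ is a linear combination of the numbers
\[
\Tr_{t^2-4Mp^n,\,t}(\Phi),\qquad t^2<4Mp^n,\quad\gcd(t,Mp)=1 .
\]
\end{theorem}

Each discriminant $D=t^2-4Mp^n$ that occurs here is prime to $Mp$ and is a square modulo $4Mp$. Hence every prime dividing $Mp$ splits in $\Q(\sqrt D)$.

\begin{proof}
Put $d:=Mp^n$ and $T:=\langle a\rangle U_MU^n$. Then
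\begin{equation}\label{eqn:T}
(Tg)(E,\iota)=\frac1d\sum_C\pi_C^*\,g(E/C,a\pi_C\iota),
\end{equation}
where $\pi_C\colon E\to E/C$ is the quotient map. The sum is over the subgroups of order $d$ that meet both $\iota(\mu_M)$ and the canonical subgroup trivially. As $TB$ takes cuspidal values, we may compute its trace on $H^0(X(v),\omega^\kappa)$ for a small $v>0$.

We first write the trace as a sum of residues. The curve $Y:=\{A\neq0\}\subset X$ is affine. So there is a section $\mathcal S(x,y)$ of $\omega^\kappa\boxtimes(\omega^{-\kappa}\otimes\Omega^1)$ on $Y\times Y$ whose only pole is a simple pole along the diagonal, with residue one. Let $\Res_{\mathcal C}$ denote the sum of the residues on the annuli $\mathcal C:=\{v/2\leq\ord_pA\leq v\}$, oriented by the supersingular discs. By the residue theorem,
\[
g(x)=-\Res_{\mathcal C}\big(\mathcal S(x,y)g(y)\big)\qquad\text{for }x\in X(v/p).
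\]
Apply $TB$ in the variable $x$. This represents $TB$ by the kernel $\mathcal S':=(TB)_x\mathcal S$, which is analytic on $X(v)\times\mathcal C$. Such a kernel is a convergent sum of kernels of rank one, and so
\[
\tr(TB)=-\Res_{\mathcal C}\big(\mathcal S'(y,y)\big).
\]
By (\ref{eqn:T}), the differential $\mathcal S'(y,y)$ is the trace of a meromorphic differential on the part of the Hecke correspondence that lies over $X(v)$. The latter can have poles only at fixed points of the correspondence. Hence $\tr(TB)$ is the sum of its residues at these points.

The cusps do not contribute. Indeed, in a local parameter $u$ coming from the Tate curve, $\mathcal S$ equals $du_y/(u_y-u_x)$ plus a holomorphic term. Powers of $\theta_x$ turn the singular term into $du_y/u_y$ times a homogeneous function of degree zero whose denominator is a power of $u_y-u_x$. On each branch of the correspondence the orders of $u_x$ and $u_y$ differ, since the $p$-part of their ratio is $p^{-n}$. So this function is bounded, and the pole is at most simple. It is cancelled by the coefficients in (\ref{eqn:B}), which vanish at the cusps.

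Any other fixed point is a pair $x_0=(E,\iota)$ together with an endomorphism $\gamma$ of degree $d$ such that $a\gamma\iota=\iota$ and $\ker\gamma$ meets the canonical subgroup trivially. The correspondence divides $\ord_pA$ by $p^n$, so $E$ is ordinary. Identify $\gamma$ with the number by which it acts on $\omega$. Then $\gamma$ is a $p$-adic unit and $\bar\gamma=d/\gamma$ is not. So $t:=\gamma+\bar\gamma$ is prime to $p$ and $t^2<4d$. Applying $\gamma^2-t\gamma+d=0$ to $\iota$ gives $at\equiv1\pmod M$.

We compute the residue at $x_0$ in the Serre-Tate coordinate $\mathbf q$ \cite{Katz81}. The existence of $\gamma$ gives $\mathbf q(x_0)^{\gamma-\bar\gamma}=1$, so $\mathbf q(x_0)=1$, and $z:=\log\mathbf q$ is a local parameter at $x_0$. Trivialize $\omega$ by the canonical differential. Then $\theta=d/dz$. The branch of the correspondence through our fixed point is $z\mapsto\mu z$ with $\mu:=\gamma/\bar\gamma\neq1$, and it acts on $\omega^\kappa$ by $\gamma^\kappa$. Since $\mathcal S$ equals $dz_y/(z_y-z_x)$ plus a holomorphic term, the residue is
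\[
\frac{\gamma^\kappa}d\sum_{i=0}^{k-1}\beta_i\operatorname*{res}_{z=0}\frac{i!\,(\theta^{k-1-i}F_0)(\mu z)}{(1-\mu)^{i+1}z^{i+1}}\,dz
=\Phi(x_0)\,\frac{\gamma^\kappa}d\sum_{i=0}^{k-1}\frac{\beta_i\,\mu^i}{(1-\mu)^{i+1}} .
\]
The factor multiplying $\Phi(x_0)$ depends only on $t$.

It remains to list the fixed points with a given $t$. Here $\gamma$ is the unit root of $z^2-tz+d$, and $E$ is any curve whose endomorphism ring contains $\gamma$. The condition $a\gamma\iota=\iota$ says that $\iota$ is an isomorphism onto the cyclic group $E[M]\cap\ker\bar\gamma$. So the fixed points map onto the Heegner divisor of discriminant $t^2-4d$ attached to the ideal $(N,\bar\gamma)$, and all fibres have the same size. This proves the theorem.
\end{proof}

\section{Eisenstein series of critical slope}\label{sec:eis}

We now choose the level. Put $L(f,\chi,z):=\sum_na_n\chi(n)n^{-z}$.

\begin{lemma}\label{lem:chi}
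Let $\Sigma$ be a finite set of primes that contains the prime divisors of $2N$ but not $p$. Then there is an odd primitive character $\chi=\prod_{l\in\Sigma}\chi_l$, whose conductor $M\geq5$ is a multiple of $N$ with set of prime divisors $\Sigma$, such that the following hold.
\begin{itemize}
\item[(i)] We have $L(f,\chi,k)\neq0$.
\item[(ii)] We have $\prod_{l\in\Sigma'}\chi_l(p)\neq1$ for every non-empty $\Sigma'\subset\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Take any odd $\chi$ whose components $\chi_l$ all have sufficiently large conductor. By Rohrlich's theorem (\cite{Roh}, see \cite[Theorem 13.5]{Kato}), only finitely many characters unramified outside $\Sigma$ violate (i). The order of $\chi_l(p)$ is divisible by a large power of $l$, while for $l'\neq l$ the $l$-part of the order of $\chi_{l'}$ divides $l'-1$. This gives (ii).
\end{proof}

Fix such a $\chi$ and put $\eps:=\chi(p)$. For odd $w$ and $\psi\in\{\chi,\bar\chi\}$, the series
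\[
G^{\ord}_{w,\psi}:=\sum_{\substack{d,e\geq1\\ p\nmid e}}\psi(d)e^{w-1}q^{de}
\]
is an ordinary Eisenstein series in $M_w^\dagger$, with character $\psi$ and $U$-eigenvalue $\psi(p)$.

For the rest of this section let $\kappa\geq3$ satisfy $\kappa\equiv1\pmod{p-1}$. Put $\lambda:=p^{\kappa-1}$ and
\[
G:=\sum_{d,e\geq1}\chi(d)e^{\kappa-1}q^{de},\qquad G^{\crit}:=G-\eps VG,\qquad G^*:=G^{\ord}_{2-\kappa,\bar\chi}.
\]
Then $G$ is a classical form on $X$, and
\begin{equation}\label{eqn:UG}
\begin{gathered}
UG=(\eps+\lambda)G-\eps\lambda VG,\qquad G^{\ord}_{\kappa,\chi}=G-\lambda VG,\\
UG^{\crit}=\lambda G^{\crit},\qquad U_MG^{\crit}=M^{\kappa-1}G^{\crit},\qquad UG^*=\bar\eps G^* .
\end{gathered}
\end{equation}
As $\lambda$ is not a root of unity, $G^{\crit}$ lies in the $\chi$-part $S_\kappa^\dagger(\chi)$ of $S_\kappa^\dagger$.

\begin{lemma}\label{lem:simple}
For all but finitely many $\kappa$, the generalized $\lambda$-eigenspace of $U$ on $S_\kappa^\dagger(\chi)$ is spanned by $G^{\crit}$.
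\end{lemma}

\begin{proof}
By (\ref{eqn:exact}), $\lambda$ is not an eigenvalue of $U$ on $S_\kappa^\dagger/\theta^{\kappa-1}M^\dagger_{2-\kappa}$. So it suffices to show that $1$ is at most a simple eigenvalue of $U$ on $M^\dagger_{2-\kappa}(\chi)$.

For $w\equiv1\pmod{p-1}$ let $Q_w$ be the characteristic polynomial of $U$ on the ordinary forms of weight $w$ and character $\chi$. By Hida theory \cite{Hida}, its coefficients are Iwasawa functions of $w$, and for $w\geq3$ the ordinary forms are classical. Among the classical forms, the cusp forms have eigenvalues of complex absolute value greater than one. The Eisenstein series correspond to the subsets $\Sigma'\subset\Sigma$, and have eigenvalues $\prod_{l\in\Sigma'}\chi_l(p)$. By Lemma \ref{lem:chi}~(ii), it follows that $1$ is a simple root of $Q_w$ for $w\geq3$. Thus $w\mapsto Q_w'(1)$ is a non-zero Iwasawa function, and it has only finitely many zeros.
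\end{proof}

We next write down the dual eigenvector. Let $G'$ be the classical Eisenstein series of weight $\kappa$ whose $n$th coefficient is $\sum_{d\mid n}\bar\chi(d)d^{\kappa-1}$ for $n\geq1$. Comparing coefficients gives $\theta^{\kappa-1}G^*=(1-V)G'$. So Lemma \ref{lem:prim}, with $Q(T)=1-T/\lambda$, provides $\Lambda\in\mathcal D_{2-\kappa}$ such that
\begin{equation}\label{eqn:Lambda}
\Lambda-\lambda^{-1}V\Lambda=G^* .
\end{equation}

\begin{proposition}\label{prop:vanish}
Suppose that $\loc_p(y_{f,K})=0$ for every $K$ in which the primes dividing $Mp$ split. Then $\langle F_0,G^{\crit},\Lambda\rangle=0$ for all but finitely many $\kappa$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:heeg} and Theorem \ref{thm:trace}, the trace of $U_MU^nB$ on $S_\kappa^\dagger(\chi)$ vanishes for every $n\geq1$. Let $e_\lambda$ be the Riesz projector of $U$ for the eigenvalue $\lambda$. It is a limit of polynomials in $U$ without constant term, and the trace is continuous on compact operators \cite{Serre}. Hence $\tr(U_Me_\lambda B)=0$. If $\kappa$ is as in Lemma \ref{lem:simple}, then this means that $e_\lambda B(G^{\crit})=0$.

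Define $\ell(g):=\Res(g\Lambda)$ for $g\in S_\kappa^\dagger(\chi)$. Since $gG^*\in S_2^\dagger$, we obtain from (\ref{eqn:Lambda}) that
\[
\ell(Ug)=\Res(g\cdot V\Lambda)=\lambda\Res\big(g(\Lambda-G^*)\big)=\lambda\,\ell(g).
\]
As $U-\lambda$ is invertible on the kernel of $e_\lambda$, we have $\ell=\ell\circ e_\lambda$. So $\ell(B(G^{\crit}))=0$, and (\ref{eqn:Bres}) gives the claim.
\end{proof}

The sections $G^{\crit}$ and $\Lambda$ do not vary continuously with $\kappa$. We therefore trade them for the ordinary series, by introducing
\[
h_i(\kappa):=\big\langle V^iF,\,G^{\ord}_{\kappa,\chi},\,G^{\ord}_{2-\kappa,\bar\chi}\big\rangle\qquad(i=0,1).
\]
Below, $|\cdot|$ is the $p$-adic absolute value.

\begin{proposition}\label{prop:relation}
There is a constant $C$ such that, if $\kappa$ is sufficiently large and $\langle F_0,G^{\crit},\Lambda\rangle=0$, then
\[
|sh_0(\kappa)+h_1(\kappa)|\leq C\,|p|^\kappa\max\big(|h_0(\kappa)|,|h_1(\kappa)|\big).
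\]
\end{proposition}

\begin{proof}
We use Lemma \ref{lem:rules}, (\ref{eqn:UF}), (\ref{eqn:UG}), and (\ref{eqn:Lambda}) throughout. Put $g_i:=\langle V^iF,G,G^*\rangle$ for $i=0,1$, and
\[
g_{-1}:=\langle UF,G,G^*\rangle=\sigma g_0-\nu g_1 .
\]
We have
\begin{equation}\label{eqn:shift}
\langle V^iF,VG,G^*\rangle=s\bar\eps\,g_{i-1}\qquad(i=0,1).
\end{equation}
For $i=1$ this is immediate. For $i=0$ we write $F=F_0+VUF$ and note that the term with $F_0$ vanishes. Consequently
\[
c_i:=\langle V^iF,G^{\crit},G^*\rangle=g_i-sg_{i-1},\qquad h_i(\kappa)=g_i-\lambda s\bar\eps\,g_{i-1}.
\]

For any $a\in\mathcal R_{2-2k}$, writing $\Lambda=G^*+\lambda^{-1}V\Lambda$ gives
\[
\langle Va,G^{\crit},\Lambda\rangle=\langle Va,G^{\crit},G^*\rangle+s\langle a,G^{\crit},\Lambda\rangle .
\]
Put $t:=\langle F,G^{\crit},\Lambda\rangle$. Taking $a=F$ and then $a=UF$, we find
\[
\langle VF,G^{\crit},\Lambda\rangle=c_1+st,\qquad
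\langle VUF,G^{\crit},\Lambda\rangle=c_0+s\sigma t-s\nu(c_1+st).
\]
Since $c_0-s\nu c_1=R(s)g_0$, it follows that
\[
\langle F_0,G^{\crit},\Lambda\rangle=R(s)t-c_0+s\nu c_1=R(s)(t-g_0).
\]
Our hypothesis therefore says that $t=g_0$.

We obtain a second expression for $t$ from the fact that $F$, $G$, and $\Lambda$ extend over the supersingular discs, so that $\langle F,G,\Lambda\rangle=0$. Put $x:=\langle VF,G,\Lambda\rangle$ and $y:=\langle F,VG,\Lambda\rangle$. Then $t=-\eps y$, and
\begin{align*}
g_1&=x-\lambda^{-1}s\langle F,UG,\Lambda\rangle=x+s\eps y=x-st,\\
s\bar\eps\,g_{-1}&=y-\lambda^{-1}s\langle UF,G,\Lambda\rangle=y+\lambda^{-1}s\nu x,
\end{align*}
where the second line starts from (\ref{eqn:shift}). Put $\delta:=\bar\eps p^\kappa$. Multiplying the second line by $\eps\delta s$ and using $s^2\nu=1/p$, we get $\delta s^2g_{-1}=-\delta st+x$. Substituting $x=g_1+st$ and $t=g_0$ yields
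\[
sg_0+g_1=\delta s\,(g_0+sg_{-1}).
\]
Both $\delta$ and $\lambda$ are $O(|p|^\kappa)$, while $s$, $\sigma$, and $\nu$ do not depend on $\kappa$. So $sg_0+g_1$ and the differences $h_i(\kappa)-g_i$ are all $O(|p|^\kappa\max(|g_0|,|g_1|))$. The proposition follows.
\end{proof}

\section{The passage to weight one}\label{sec:one}

Put $\kappa_j:=1+(p-1)p^j$. These weights tend to infinity as real numbers, and to one $p$-adically. Note that $h_i(\kappa)$ is also defined for $\kappa=1$.

\begin{lemma}\label{lem:limit}
We have $h_i(\kappa_j)\to h_i(1)$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Write $G^{\ord}_{\kappa_j,\chi}=A^{p^j}u_j$ and $G^{\ord}_{2-\kappa_j,\bar\chi}=A^{-p^j}u_j'$. Then $u_j$ and $u_j'$ have weight one, and they are defined over a fixed finite extension of $\Q_p$. Choose $v>0$ such that $|A/VA-1|<1$ on $X(v)$. We have
\[
\eps u_j=U\big((A/VA)^{p^j}u_j\big),
\]
so $u_j$ extends to $X(v)$, and $(A/VA)^{p^j}\to1$ there. Since $U$ is compact, any bounded sequence of scalar multiples of the $u_j$ has a convergent subsequence. The $q$-expansion of $u_j$ tends coefficientwise to that of $G^{\ord}_{1,\chi}$. If the $u_j$ were unbounded, then rescaling would produce a non-zero limit with zero $q$-expansion. So they are bounded, and $u_j\to G^{\ord}_{1,\chi}$ on $X(v)$. Similarly $u_j'\to G^{\ord}_{1,\bar\chi}$.

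The bidifferential operator $(u,u')\mapsto[A^nu,A^{-n}u']$ on $X(v)$ depends polynomially on $n$. As $p^j\to0$, the brackets $[A^{p^j}u_j,A^{-p^j}u_j']$ converge on $X(v)$ to $[G^{\ord}_{1,\chi},G^{\ord}_{1,\bar\chi}]$. The claim follows, since residues are continuous.
\end{proof}

Let $\mathcal G$ be the classical Eisenstein series of weight one
\[
\mathcal G:=\tfrac12L(0,\chi)+\sum_{d,e\geq1}\chi(d)q^{de},
\]
and define $\mathcal G'$ in the same way with $\bar\chi$ in place of $\chi$. Then $[\mathcal G,\mathcal G']$ is a cusp form of weight $2k$ for $\Gamma_0(M)$.

\begin{proposition}\label{prop:one}
We have $sh_0(1)+h_1(1)=\left(1-\frac1p\right)\Res\big(VF\cdot[\mathcal G,\mathcal G']\big)$.
\end{proposition}

\begin{proof}
We have $G^{\ord}_{1,\chi}=\mathcal G-V\mathcal G$ and $U\mathcal G=(1+\eps)\mathcal G-\eps V\mathcal G$, and likewise for $\mathcal G'$ with $\bar\chi$ and $\bar\eps$. Also $\langle F,\mathcal G,\mathcal G'\rangle=0$. Put
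\[
x:=\langle VF,\mathcal G,\mathcal G'\rangle,\qquad y:=\langle F,V\mathcal G,\mathcal G'\rangle,\qquad z:=\langle F,\mathcal G,V\mathcal G'\rangle .
\]
Lemma \ref{lem:rules} and (\ref{eqn:UF}) give
\[
h_0(1)=-y-z-s\nu x,\qquad h_1(1)=x+s\eps y+s\bar\eps z .
\]
Hence
\[
sh_0(1)+h_1(1)=\left(1-\tfrac1p\right)x+s(\eps-1)(y-\bar\eps z),
\]
and it remains to show that $y=\bar\eps z$. For this, consider
\[
W(a):=\langle a,V\mathcal G,\mathcal G'\rangle-\bar\eps\langle a,\mathcal G,V\mathcal G'\rangle .
\]
Then $W(Va)=s\langle a,\mathcal G,U\mathcal G'\rangle-s\bar\eps\langle a,U\mathcal G,\mathcal G'\rangle=sW(a)$. It follows that $R(s)W(F)=W(F_0)$, which is zero by Lemma \ref{lem:rules}~(i). Thus $W(F)=0$, as required.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to produce one field $K$ for every $S$. Indeed, we may then add to $S$ a prime that ramifies in $K$, and repeat. Suppose that there is no such field. Choose $\chi$ and $M$ as in Lemma \ref{lem:chi}, with $\Sigma:=(S\cup\{2\})\setminus\{p\}$.

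By Proposition \ref{prop:vanish}, the estimate of Proposition \ref{prop:relation} holds for $\kappa=\kappa_j$ and all large $j$. Letting $j\to\infty$ and using Lemma \ref{lem:limit}, we obtain $sh_0(1)+h_1(1)=0$. By Proposition \ref{prop:one} and Lemma \ref{lem:cup}, the cusp form $[\mathcal G,\mathcal G']$ is then orthogonal to $f$.

On the other hand, since $\chi$ is primitive, $\mathcal G$ is a non-zero multiple of the Eisenstein series of weight one attached to the infinite cusp of $\Gamma_0(M)$. So the Rankin-Selberg method \cite[Theorem 2]{Shi} shows that the Petersson product of $f$ and $[\mathcal G,\mathcal G']$ is a non-zero multiple of the value at $z=k$ of
\[
\sum_{n\geq1}a_n\bigg(\sum_{d\mid n}\chi(d)\bigg)n^{-z}=\frac{L(f,z)\,L(f,\chi,z)}{L(2z-2k+1,\chi)} .
\]
This value is non-zero, by our hypothesis and Lemma \ref{lem:chi}~(i). This contradiction completes the proof.
\end{proof}

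\begin{proof}[Proof of Corollary \ref{cor:selmer}]
By \cite{FH}, there is a quadratic character $\psi_0$ of conductor prime to $Np$ such that $g:=f\otimes\psi_0$ has $L(g,k)\neq0$. The prime $p$ is admissible for $g$, so Theorem \ref{thm:main} gives infinitely many $K$ with $y_{g,K}\neq0$. For each of them $y_{g,K}$ spans
\[
H^1_{\mathrm f}(K,\VV_g)=H^1_{\mathrm f}(\Q,\VV_g)\oplus H^1_{\mathrm f}(\Q,\VV_g\otimes\chi_K),
\]
where $\chi_K$ is the character of $K$. This is Nekov\'a\v r's theorem \cite[Theorem 13.1]{Nek92}, which holds for $p\nmid 2N_g$, with $N_g$ the level of $g$, by \cite[\S II.6.5]{Nek95}. Since $L(g,k)\neq0$, the first summand vanishes by Kato's theorem \cite[Theorem 14.2]{Kato}. So we may take $\psi=\psi_0\chi_K$.
\end{proof}

\section{Maass-Jacobi Poincar\'e series}\label{sec:MJ}

Put $\zeta:=e^{2\pi iz}$. For $k\geq2$ the series $P_{2-k,m}$ is a semi-holomorphic Maass-Jacobi form, which we normalize to have principal part
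\[
\sum_{r\equiv1\ (\mathrm{mod}\ 2m)}q^{\frac{r^2-1}{4m}}\left(\zeta^r+(-1)^k\zeta^{-r}\right).
\]
Its theta components form a vector-valued Maass Poincar\'e series of weight $\frac32-k$. Write $c(D,r)$ for the coefficient of $q^n\zeta^r$ in its holomorphic part, where $D=r^2-4mn$.

Let $D<0$ be a fundamental discriminant with $D\equiv r^2\pmod{4m}$, and define
\[
\Psi_{D,r}(\tau):=\sum_Q Q(\tau,1)^{-k}.
\]
Here $Q$ runs over all forms $[ma,b,c]$ of discriminant $D$, positive or negative definite, with $b\equiv r\pmod{2m}$. This is a meromorphic modular form of weight $2k$ for $\Gamma_0(m)$ that vanishes at the cusps. For a hyperbolic $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(m)$, let $C_\gamma$ be a path from a point $\tau_0$ to $\gamma\tau_0$ that avoids the poles, weighted by $(c\tau^2+(d-a)\tau-b)^{k-1}$. We need two facts from \cite{ABS}, where a multiple of $\Psi_{D,r}$ appears as the canonical meromorphic form attached to a Heegner divisor, and as the theta lift of the Poincar\'e series.
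\begin{enumerate}
\item The Fourier coefficients of $\pi^{-k}\Psi_{D,r}$ are $\Qbar$-linear combinations of the numbers $c(Dn^2,rn)$ with $n\geq1$.
\item The integral of $\Psi_{D,r}$ over each $C_\gamma$ is real.
\end{enumerate}

We use the period conjecture for mixed motives over $\Qbar$ \cite{HMS} through the following consequence.
\begin{itemize}
\item[(P)] Let $\eta$ be an algebraic de Rham class of a motive $\mathcal M$. Then there is a submotive $\mathcal M'$, containing $\eta$, on which every rational cycle that has period zero against $\eta$ vanishes.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Let $p$ be admissible for $f$. By Theorem \ref{thm:main}, there are infinitely many $K$ with $y_{f,K}\neq0$ in which the primes dividing $2m$ split. Let $D$ be the discriminant of one of them, choose $r$, and put $\Psi:=\Psi_{D,r}$. It suffices to show that some $c(Dn^2,rn)$ is transcendental. Suppose otherwise. Then $\pi^{-k}\Psi$ is defined over $\Qbar$, by (1).

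Let $\mathcal M$ be the first cohomology of the complement of the cusps and the poles of $\Psi$ in $X_0(m)$, with coefficients in $\mathcal H_{2k-2}$. Let $\mathcal M_0\subset\mathcal M$ be the parabolic cohomology of $X_0(m)$. Consider the cycle
\[
\Delta:=\Delta_{D,r}+(-1)^k\Delta_{D,-r}
\]
of level $m$. The classes in $\mathcal M$ whose residue is a multiple of the class of $\Delta$ form an extension
\begin{equation}\label{eqn:ext}
0\to\mathcal M_0\to\mathcal M_\Delta\to\Q(-k)\to0,
\end{equation}
whose $p$-adic realization defines the Abel-Jacobi image of $\Delta$. Since $L(f,k)\neq0$, the Fricke eigenvalue of $f$ is $(-1)^k$. So this image projects to $2y_{f,K}$ at level $N$. Restriction to a finite extension of $K$ is injective on $H^1(K,\VV_f)$, and hence (\ref{eqn:ext}) does not split over $\Qbar$.

At the root $x$ of a positive definite form $Q$, the residue of the class of $Q(\tau,1)^{-k}$ is a multiple of $Q^{k-1}$, and so is the class of $\Delta_x$. Both multiples are non-zero and depend only on $k$ and $D$. Thus $\pi^{-k}\Psi$ defines an algebraic de Rham class $\eta$ of $\mathcal M_\Delta$ that does not lie in $\mathcal M_0$.

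Let $\gamma'$ be the conjugate of $\gamma$ by $\operatorname{diag}(-1,1)$, and take $C_{\gamma'}$ along the mirror image of $C_\gamma$. We have $\overline{\Psi(-\bar\tau)}=(-1)^k\Psi(\tau)$, so the integrals of $\Psi$ over $C_\gamma$ and $C_{\gamma'}$ are complex conjugates. By (2) they are equal. Hence the rational cycles $C_\gamma-C_{\gamma'}$ have period zero against $\eta$, and they vanish on the submotive $\mathcal M'$ given by (P).

A cusp form that is killed by all of these cycles is zero, by the Eichler-Shimura isomorphism and the fact that the $C_\gamma$ detect parabolic cohomology \cite{Katok}. Every non-zero submotive of $\mathcal M_0$ contains the class of a non-zero cusp form, because $\mathcal M_0$ has Hodge types $(2k-1,0)$ and $(0,2k-1)$. Therefore $\mathcal M'\cap\mathcal M_0=0$. But then $\mathcal M'\cap\mathcal M_\Delta$, which contains $\eta$, splits (\ref{eqn:ext}). This is a contradiction.
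\end{proof}

\end{document}
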